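# Ballantine's theorem for diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$, every orientation-preserving diffeomorphism of $\mathbb R^n$ is a composition of $N(n)$ gradients of smooth convex functions. This fails in the plane, and necessarily $N(n)\ge n$. On a closed Riemannian manifold of dimension at least four, optimal transport maps generate $\mathrm{Diff}_0$ in boundedly many steps if and only if the fundamental group is finite. Together with our results in lower dimensions, this answers a question of Abdelgalil and Georgiou for all closed manifolds except the 3-manifolds with nontrivial finite fundamental group. Along the way we prove that $\mathrm{Diff}_0$ of every closed 4-manifold is uniformly perfect.

## 1. Introduction

All diffeomorphisms are $C^\infty$, and closed manifolds are connected.

Ballantine [Bal] proved that every real matrix of positive determinant is a product of five symmetric positive definite matrices. These matrices are the linear optimal transport maps. Their nonlinear counterparts are as follows.

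- A diffeomorphism of $\mathbb R^n$ is *Brenier* if its Jacobian is everywhere symmetric positive definite. Equivalently, it is $\nabla u$ with $D^2u>0$.
- A diffeomorphism $T$ of a closed Riemannian manifold $M$ is *optimal* if there is $\phi\in C^\infty(M)$ such that each $x$ minimizes $\phi+\frac12d(\cdot,Tx)^2$. Equivalently, $T=\exp(\nabla\phi)$ with $\phi$ smooth and $\frac12d^2$-convex.

Both classes are closed under inversion. Let $w(M)\le\infty$ be the least $k$ such that every element of $\mathrm{Diff}_0(M)$ is a product of $k$ optimal diffeomorphisms.

**Previous results.** Abdelgalil and Georgiou proved that optimal diffeomorphisms generate a dense subgroup of $\mathrm{Diff}_0(M)$ [AG1]. They then proved that they generate the whole group, with a bounded number of factors in a neighbourhood of the identity [AG2]. They left open whether $w(M)<\infty$, which is the analogue of Ballantine's uniform bound. I know of no earlier answer for any $M$ of dimension at least two, and of no earlier finite factorization of arbitrary diffeomorphisms of $\mathbb R^n$.

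**Theorem A.**
1. For each $n\ge3$ there is $N(n)$ such that every orientation-preserving diffeomorphism of $\mathbb R^n$ is a composition of $N(n)$ Brenier diffeomorphisms.
2. Necessarily $N(n)\ge n$.
3. The diffeomorphism $z\mapsto e^{i|z|^2}z$ of the plane is not a finite composition of Brenier diffeomorphisms.

The factorization is exact, and no condition is imposed on the derivatives or at infinity.

**Theorem B.** Let $M$ be a closed Riemannian $n$-manifold. Then $w(M)\ge n$, and:
1. $w(M)<\infty$ if $n=1$, if $M$ is diffeomorphic to $S^3$, or if $n\ge4$ and $\pi_1M$ is finite.
2. $w(M)=\infty$ if $n=2$, or if $n\ge3$ and $\pi_1M$ is infinite.

By the Poincaré conjecture, the only case left undecided is that of 3-manifolds with nontrivial finite fundamental group.

It is pointed out in [AG1] that a uniform bound would be the key to a control problem of Brockett [Br], partially solved in [AG3]. We obtain the following.

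**Corollary C.** Let $(A,B)$ be a controllable pair on $\mathbb R^n$, $n\ge3$, and let $T>0$. Every orientation-preserving diffeomorphism of $\mathbb R^n$ is the time-$T$ map of $\dot x=Ax+Bv(t,x)$ for some smooth feedback $v$.

The proofs rest on three results about diffeomorphism groups. Write $G(X)$ for the group of end maps of compactly supported isotopies of $X$ starting at the identity. A compactly supported diffeomorphism of $\mathbb R^n$ is *elementary* if it changes only one coordinate. A group is *bounded* if every conjugation-invariant norm on it is bounded.

**Theorem D.**
1. For $n\ge3$, every element of $G(\mathbb R^n)$ is a product of at most $C(n)$ elementary maps.
2. Let $M=S^3$, or let $M$ be closed of dimension at least four with finite $\pi_1$. For every finite open cover $\mathcal U$ there is $k$ such that each element of $G(M)$ is a product of $k$ elements of $\bigcup_{U\in\mathcal U}G(U)$.
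3. For every closed 4-manifold $M$, the group $G(M)$ is bounded. In particular it is uniformly perfect.

Part 1 was known without a bound on the number of factors, and is used in that form in the theory of normalizing flows [I+]. The analogue of part 2 for homeomorphisms is known for spheres, and Rosendal [R] describes it as completely open for other manifolds with finite $\pi_1$. Part 3 was known in dimensions other than 2 and 4, and for 4-manifolds without 2-handles [BIP, Ts1, Ts2].

**The idea.** Every element of $G(\mathbb R^n)$ is a bounded product of conjugates $hs^{\pm1}h^{-1}$ of one map $s$ that moves points along parallel lines. Such an $s$ splits into boundedly many pieces, each supported in tubes as thin as we like. So, however complicated $h$ is, we only have to reproduce it near a union of arcs. In dimension at least three, every arc can be straightened in boundedly many moves.

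## 2. Tools

We use three known results.

**(K1)** [AG2, Theorem 1]. There is $r(n)$ such that, on every closed Riemannian $n$-manifold, all diffeomorphisms in some $C^\infty$-neighbourhood of the identity are products of $r(n)$ optimal diffeomorphisms.

**(K2)** (See [Ban].) For connected $X$, the group $G(X)$ is simple (Thurston). For any open cover $\mathcal U$, it is generated by the subgroups $G(U)$. If $X$ is closed and $\mathcal U$ is finite, then $\#\mathcal U$ factors suffice near the identity.

**(K3)** $G(X)$ is bounded if $X$ is $\mathbb R^n$, $S^{n-1}\times\mathbb R$ with $n\ge2$, or the interior of a compact connected 4-dimensional handlebody with handles of index at most one [BIP, Theorem 1.17]. It is also bounded if $X$ is closed of dimension other than 2 and 4 [BIP, Ts1, Ts2].

The least number of conjugates of $s^{\pm1}$ needed to write an element is a conjugation-invariant norm. Hence:

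**(∗)** If $X$ is connected, $G(X)$ is bounded and $s\in G(X)\setminus\{\mathrm{id}\}$, there is $m$ such that every element of $G(X)$ is a product of at most $m$ conjugates of $s^{\pm1}$.

We also use a constrained form of isotopy extension. Suppose an isotopy of a compact submanifold of $\mathbb R^n$ has velocity in a fixed linear subspace. Then it extends to a compactly supported ambient isotopy with velocity in that subspace: extend the components of the velocity as functions on space-time.

Finally, every compact subset of $\mathbb R^d$ can be covered by finitely many open balls of any given radius $\varepsilon$, divided into $q(d)$ families, so that within each family the concentric closed balls of radius $2\varepsilon$ are disjoint. To see this, centre the balls on a lattice and colour it by residues. We call this a *lattice cover*.

The next lemma is a simple case of Gromov's principle of homotopies of bounded width.

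**Lemma 1.** Let $Y$ be a closed Riemannian manifold with finite $\pi_1$, let $y_0\in Y$ and let $\eta>0$. There is $k$ such that for every smooth path $\gamma$ in $Y$ there are smooth paths $\gamma=\gamma_0,\gamma_1,\dots,\gamma_k\equiv y_0$ with $\sup_t d(\gamma_{j-1}(t),\gamma_j(t))<\eta$.

*Proof.* Lift to the compact universal cover and fix a fine triangulation of it. Every path is uniformly close to a path in the 1-skeleton. Fix one homotopy contracting the 1-skeleton, within the cover, to a lift of $y_0$. It is uniformly continuous, so it can be cut into a fixed number of small steps. Apply these to the path, project to $Y$, and smooth. ∎

## 3. Bounded generation by elementary maps

In this section $n\ge3$, and $O(1)$ denotes a bound depending only on $n$. Elementary maps lie in $G(\mathbb R^n)$, by linear interpolation.

Let $L(f)$ be the least number of elementary maps with product $f$. For a map $h$ defined near a compact set $K$, put
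$$L_K(h)=\min\{L(g):g=h\text{ near }K\}.$$
Then $L_K(h'h)\le L_{h(K)}(h')+L_K(h)$. A bound on $L_K(h)$ also holds on all compact subsets of some neighbourhood of $K$. For a diffeomorphism $h$ of $\mathbb R^n$ and $s,S\in G(\mathbb R^n)$ we have
$$L(hsh^{-1})\le L(s)+2L_K(h)\quad\text{if }\operatorname{supp}s\subset K,\tag{1}$$
$$L_K(h)\le L(hSh^{-1})+L_{S(K)}(h)+L(S).\tag{2}$$
The second inequality comes from the identity $h=(hSh^{-1})^{-1}hS$.

A *radial map* is a diffeomorphism $x\mapsto\psi(|x|)x/|x|$, possibly about another centre, with $\psi'>0$ and $\psi$ linear near $0$. Radial maps are Brenier.

**Lemma 2.**

(a) If a smooth map $f$ is the identity outside a compact set and the leading principal minors of $Df$ are positive, then $L(f)\le n$. The condition on minors holds if $\|Df-I\|<1$ or if $f$ is Brenier.

(b) If $h$ changes only $x_i$, and $\partial_ih_i>0$ on a convex neighbourhood of $K$, then $L_K(h)\le1$. Moreover $L_K(h)=O(1)$ if $h$ is affine with positive determinant, or if $h$ is *triangular*: for some ordering of the coordinates, $h_i$ depends only on $x_1,\dots,x_i$ and $\partial_ih_i>0$ on $\mathbb R^n$.

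(c) If $h$ is an orientation-preserving diffeomorphism and $K$ is compact, then $L_{K'}(h)=O(1)$ for all compact $K'\subset K$ of sufficiently small diameter.

(d) If finitely many maps $f_j$ have compact supports in disjoint open round balls $B_j$, and $L(f_j)\le k$, then $L(\prod f_j)\le n(k+2)$.

*Proof.* (a) The maps $F_i=(f_1,\dots,f_i,x_{i+1},\dots,x_n)$ are proper local diffeomorphisms, hence diffeomorphisms. Each $F_iF_{i-1}^{-1}$ is elementary.

(b) For the first claim, apply constrained isotopy extension to the linear interpolation from the identity to $h$. A triangular map is a composition of $n$ such maps. An affine map is a triangular map composed with a rotation. A rotation is a product of $O(1)$ rotations close to $I$, each of which has an LU factorization with positive diagonals.

(c) Let $A_p$ be the affine approximation to $h$ at $p\in K$, and put $e=A_p^{-1}h$. On $B(p,2\eta)$ we have $|e-\mathrm{id}|\le C\eta^2$ and $\|De-I\|\le C\eta$, uniformly in $p$. For small $\eta$, cut off $e-\mathrm{id}$ outside $B(p,\eta)$ and apply (a) and (b).

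(d) Conjugate $f_j$ by a homothety about the centre of $B_j$, with ratio so small that all $k$ conjugated factors are supported in $B_j$. On $\operatorname{supp}f_j$ this homothety agrees with a radial map $r_j$ supported in $B_j$. By (a), $L(\prod r_j)\le n$. Now multiply the factorizations of the maps $r_jf_jr_j^{-1}$ layer by layer. Grouping factors by coordinate, each of the $k$ layers has length at most $n$. ∎

### Germs along arcs

Write points as $(x,t)\in\mathbb R^{n-1}\times\mathbb R$. An *arc* is a smooth embedding of $[1,2]$; we use the same letter for its image. Define its cost by
$$c(\gamma)=\min\{L(g):g(0,t)=\gamma(t)\text{ for }t\in[1,2]\}.$$
By Lemma 2(a), a sufficiently small perturbation of $\gamma$ changes $c(\gamma)$ by at most $n$.

Call $\gamma$ *monotone* if one of its coordinates is nondecreasing. **Monotone arcs have cost $O(1)$.** Indeed, after a perturbation and a rotation, $\gamma=(p,z)$ with $z'>0$. Extending $p$ and $z$ to $\mathbb R$, the map $(x,t)\mapsto(x+p(t),z(t))$ is triangular.

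**Lemma 3.** For every arc $\gamma$ and every orientation-preserving diffeomorphism $h$,
$$L_\gamma(h)\le c(\gamma)+c(h\gamma)+O(1).$$

*Proof.* It suffices to show that $L_E(h)=O(1)$ when $h$ fixes $E=\{0\}\times[1,2]$ pointwise. By Gram–Schmidt,
$$Dh(0,t)=\begin{pmatrix}R(t)\Lambda(t)&0\\ b(t)&1\end{pmatrix},$$
where $R(t)\in SO(n-1)$ and $\Lambda(t)$ is lower triangular with positive diagonal. The maps $\sigma(x,t)=(\Lambda(t)x,t)$ and $\beta(x,t)=(x,t+b(t)x)$ have $L_E=O(1)$ by Lemma 2(b).

The path $R$ may twist arbitrarily often. We handle it by Dirac's belt trick. Since $\pi_1SO(n)$ is finite, Lemma 1 gives
$$R(t)\oplus1=R_1(t)\cdots R_k(t),\qquad R_j(t)\in SO(n),\quad\|R_j-I\|<\tfrac12,\quad k=O(1).$$
Extend each $R_j$ to $[0,\infty)$ with the same bound, so that $R_j=I$ outside $[\frac12,3]$. Put $\rho_j(y)=R_j(|y|)y$ for $y\in\mathbb R^n$.

Conjugation by a radial map with profile $\psi$ replaces $R_j$ by $R_j\circ\psi$. Choose this radial map compactly supported, with $\psi(r)=r^\epsilon$ on $[2^{-1/\epsilon},3^{1/\epsilon}]$. For small $\epsilon$ we have $r\|(R_j\circ\psi)'(r)\|<\frac12$, so the derivative of the conjugate is within distance less than $1$ of $I$. Hence $L(\rho_j)\le3n$.

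The product $\rho=\rho_1\cdots\rho_k$ fixes $E$ pointwise and has derivative $R\oplus1$ there. So $e=(\rho\sigma\beta)^{-1}h$ agrees with the identity to first order along $E$. Cutting off $e-\mathrm{id}$ in a thin neighbourhood of $E$, as in Lemma 2(c), gives $L_E(e)\le n$. ∎

### Slides and thin tubes

Now let $t$ be any one of the coordinates and $x$ the others. A *slide* is the time-one map of a vector field $a(x)v(t)\partial_t$, with $a$ and $v$ compactly supported. Slides are elementary. Fix a compact interval $J\supset\operatorname{supp}v$. Call a finite set $F\subset\mathbb R^{n-1}$ *generic* if each coordinate function is injective on $F$.

**Lemma 4.** Let $s$ be a slide, and let $\mathcal V$ be a finite family of open sets covering $K=\operatorname{supp}a\times J$. Then $s$ is a product of $O(1)$ slides. Each is generated by a field supported in a compact set $N$ for which there is a generic $F$ with the following property:

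> For every neighbourhood $W$ of $F\times J$ there are commuting maps $S_V\in G(V)$, $V\in\mathcal V$, with $L(S_V)\le n$, whose product $S$ sends $N$ into $W$.

*Proof.* Choose nonnegative $\lambda_V\in C_c^\infty(V)$ whose sum is positive on $K$. Take $\varepsilon$ so small that the sum is positive on the $\varepsilon$-neighbourhood of $K$, and that the closed $2\varepsilon$-neighbourhood of $\operatorname{supp}\lambda_V$ lies in $V$.

Take a lattice cover of $\operatorname{supp}a$ by $\varepsilon$-discs meeting it, and perturb the centres to be generic. A partition of unity splits $a$ into one summand per family. The corresponding slides commute and have product $s$. The field for the family with centres $F$ is supported in $N=\bigcup_{p\in F}\bar D(p,\varepsilon)\times J$.

Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $S_V$ be the time-$\tau$ map of the field given on each $D(p,2\varepsilon)\times\mathbb R$, $p\in F$, by
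$$-\lambda_V(p,t)\,\chi(|x-p|/\varepsilon)\,(x-p)\cdot\partial_x .$$
This field is supported in $V$, and the fields for different $V$ commute. The map $S_V$ preserves $t$ and is radial on each disc. All its principal minors are therefore positive, so $L(S_V)\le n$ for every $\tau$. As $\tau\to\infty$, the product contracts $N$ uniformly to $F\times J$. ∎

**Lemma 5.** Let $s$ be a slide and $h$ an orientation-preserving diffeomorphism. If $L_{F\times J}(h)\le k$ for all generic $F$, then $L(hsh^{-1})\le O(1)\,(k+1)$.

*Proof.* Take a lattice cover of $h(K)$ by balls $B$ so small that $L_{h^{-1}(\bar B)}(h)=O(1)$, using Lemma 2(c). Apply Lemma 4 to the sets $V=h^{-1}(B)$, and consider one of the resulting slides $s'$.

By (1), each $hS_Vh^{-1}$ has length $O(1)$, and it is supported in $B$. These maps commute. Applying Lemma 2(d) to each family of balls gives $L(hSh^{-1})=O(1)$. The product $S$ also preserves $t$ and is radial on each disc, so $L(S)\le n$. Neither bound depends on $W$.

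For small $W$ we have $L_{S(N)}(h)\le k$. Then (2) gives $L_N(h)\le k+O(1)$, and (1) gives $L(hs'h^{-1})\le2k+O(1)$. ∎

### Straightening arbitrary arcs

Dimension three needs two further lemmas. We call $x_3$ the *height*.

**Lemma 6.** If $H\in G(\mathbb R^3)$ preserves height, then $L_K(H)=O(1)$ for every compact $K$.

*Proof.* Let $s$ be a slide in direction $x_1$ or $x_2$. For generic $F$, the segments of $F\times J$ are horizontal and lie at distinct heights. They are therefore contained in a single arc $\gamma$ of nondecreasing height. Both $\gamma$ and $H\gamma$ are monotone, so Lemmas 3 and 5 give $L(HsH^{-1})=O(1)$.

We may take $K=[-R,R]^3$. A product $S$ of two such slides sends $K$ into any prescribed neighbourhood of the vertical segment $E=\{0\}\times[-R,R]$. Both $E$ and $H(E)$ are monotone, so $L_E(H)=O(1)$ by Lemma 3. Now apply (2). ∎

An *expanding zigzag* is a smooth function $z$ on $[1,2]$ with a partition $1=t_0<\dots<t_m=2$ such that $z(t_k)=(-1)^k(k+1)$ and $z'$ vanishes only at $t_1,\dots,t_{m-1}$.

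**Lemma 7.** If two arcs $\gamma,\gamma'$ in $\mathbb R^3$ have the same height function $z$, and $z$ is an expanding zigzag, then $\gamma'=H\gamma$ for some height-preserving $H\in G(\mathbb R^3)$.

*Proof.* We make the arcs agree on $[t_k,2]$, by downward induction on $k$. At each stage it suffices to find a height-preserving isotopy of the subarc in question. Constrained isotopy extension then carries the rest of $\gamma$ along.

Suppose the arcs agree on $[t_k,2]$, where $0<k<m$. They have the same derivative at $t_k$. So for small $\delta$, linear interpolation between their restrictions to $[t_k-2\delta,2]$ is an isotopy. We may thus assume that they agree on that interval.

Put $Z=z([t_{k-1},t_k-\delta])$. Because the zigzag expands, $Z$ lies in the interior of $z([t_j,t_{j+1}])$ for every $j\ge k$. The common subarc $\gamma((t_k-\delta,2])$ therefore meets the slab $\mathbb R^2\times Z$ in $m-k$ disjoint smooth graphs over all of $Z$. Their complement in the slab is diffeomorphic, preserving height, to $\Omega\times Z$, where $\Omega$ is a punctured plane.

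On $[t_{k-1},t_k-\delta]$ our arcs now give two paths in $\Omega$ that agree near the right endpoint. The left endpoint is free, so they are homotopic relative to a neighbourhood of the right endpoint. Since $z$ is injective on this interval, the homotopy gives injective curves in $\Omega\times Z$.

These curves are immersed except possibly at $t_{k-1}$, when $z'(t_{k-1})=0$. There we need the velocity in $\Omega$ to stay nonzero. This holds for a generic homotopy, since $\dim\Omega=2$. We obtain the required isotopy of $\gamma|_{[t_{k-1},2]}$.

The induction starts on $[t_{m-1},2]$ by the same argument, with $\Omega=\mathbb R^2$ and both ends free. ∎

**Proposition 8.** Every arc in $\mathbb R^n$, $n\ge3$, has cost $O(1)$.

*Proof.* Write $\gamma=(p,z_0)$, where $z_0$ is the last coordinate, and perturb so that $p$ is generic.

If $n\ge4$, then $p$ is an embedding. Linear interpolation from $z_0(t)$ to $t$ is then an isotopy with vertical velocity. So one elementary map makes $\gamma$ monotone.

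If $n=3$, then $p$ is an immersion with finitely many double points, all at interior parameters, and no triple points. Choose an expanding zigzag $z$ that is positive at every overcrossing parameter and negative at every undercrossing parameter. Linear interpolation from $z_0$ to $z$ preserves all crossings, so one elementary map takes $\gamma$ to $(p,z)$. By Lemmas 7 and 6, a further $O(1)$ elementary maps take this arc to the monotone arc $(t,0,z(t))$. ∎

**Proof of Theorem D(1).** Fix a nontrivial slide $s$. Every set $F\times J$ lies in an arc. By Proposition 8 and Lemma 3, $L_{F\times J}(h)=O(1)$ for all $h\in G(\mathbb R^n)$. Lemma 5 gives $L(hsh^{-1})=O(1)$, and (∗) finishes the proof. ∎

## 4. Boundedness in dimension four

We prove Theorem D(3). The geometric input is the familiar fact that finger moves can be made before Whitney moves; see Quinn [Q, §4].

Fix a conjugation-invariant norm on $G(M)$. Finitely many disjoint closed balls lie in one ball, and any ball can be isotoped into a fixed chart. So by (K3), the norm is uniformly bounded on end maps of isotopies supported in finite disjoint unions of closed balls. By (K2), it is also bounded near the identity.

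Fix a handle decomposition of $M$. Let $H_0$ be the union of the handles of index at most 1, and $H_1$ the union of those of index at least 3, separated from each other by collars. Put $X=M\setminus(H_0\cup H_1)$. Let $C$ and $C^*$ be the cores and cocores of the 2-handles, extended through the collars. They are properly embedded finite unions of open discs in $X$, transverse to each other.

The complements of $Q=H_1\cup C^*$ and $P=H_0\cup C$ are diffeomorphic to the interiors of $H_0$ and $H_1$. By (K3), the norm is bounded on $G(M\setminus Q)$, on $G(M\setminus P)$, and uniformly on their conjugates.

**Step 1: it suffices to bound the norm on $G(X)$.** Let $\Gamma$ be the union of graph spines of $H_0$ and $H_1$, and let $f_t$ be an isotopy from the identity to $f$. After a small perturbation, the track $(x,t)\mapsto f_t(x)$ of $\Gamma$ is an immersed 2-complex with finitely many double points.

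We isotope $Q$ off this track. First make the spine of $H_1$ miss it, by general position, and shrink $H_1$ towards its spine. Next make $C^*$ meet the track transversely in finitely many points $f_{t_i}(x_i)$. We may assume that the $x_i$ are distinct interior points of edges whose trajectories avoid the double points. Push $C^*$ along the disjoint arcs $\{f_t(x_i):t_i\le t\le1\}$ and off the free edge of the track.

The resulting copy $Q'$ of $Q$ misses the track. Cutting off the generating field of $f_t$ gives $f=af'$ with $a\in G(M\setminus Q')$ and $f'\in G(M\setminus\Gamma)$. Finally, $f'$ is conjugate into $G(X)$, because $H_0\cup H_1$ can be shrunk into any neighbourhood of $\Gamma$.

**Step 2: two bounded subgroups.** Let $\mathcal A\subset G(X)$ consist of the end maps of compactly supported isotopies preserving $C^*$. Define $\mathcal B$ in the same way with $C$.

Given such an isotopy $a_t$ for $\mathcal A$, its support meets $C^*$ inside a finite union of disjoint closed discs. Multiply its generating field by a function that equals $1$ near these discs and is supported in disjoint balls around them. The new flow $e_t$ agrees with $a_t$ near $Q$, so $e_1^{-1}a_1\in G(M\setminus Q)$. Thus the norm is bounded on $\mathcal A$, and likewise on $\mathcal B$.

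**Step 3: finger moves.** For $g\in G(X)$ with $gC$ transverse to $C^*$, write $[g]=\mathcal Ag\mathcal B$.

Consider a chart $\mathbb R^4\hookrightarrow X$, with coordinates $(x,y,u,v)$, in which
$$gC=\{u=0,\ y=1\},\qquad C^*=\{y=v=0\}.$$
A *finger move for $g$* is a diffeomorphism $b$ supported inside the *box* $[-2,2]^4$ of such a chart that changes only $y$ and satisfies $bgC=\{u=0,\ y=\varphi(x,v)\}$, where $\varphi(\cdot,0)$ has exactly two zeros, both simple. Its *arc* is $\{x=u=v=0,\ 0\le y\le1\}$. Its *Whitney disc* is $\{u=v=0,\ \varphi(x,0)\le y\le0\}$. The chart can be shrunk to any neighbourhood of the box. We need three properties.

(i) If $e$ is the end of a compactly supported isotopy preserving $gC$ and $C^*$, then $ebe^{-1}$ is a finger move with $[ebe^{-1}g]=[bg]$. Indeed, $e\in\mathcal A$ and $g^{-1}e^{-1}g\in\mathcal B$.

(ii) The box can be moved into any neighbourhood of the arc by an isotopy preserving $gC$ and $C^*$. It can also be moved into any neighbourhood of the Whitney disc by an isotopy preserving $bgC$ and $C^*$.

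For the first claim, contract $x,u,v$ and compress $y$ towards $[0,1]$. For the second, replace $y$ by $y-\varphi(x,v)+\varphi(x,0)$ and contract $u,v$. Then compress the $(x,y)$-plane towards the bigon between $y=0$ and $y=\varphi(x,0)$, preserving both curves. Cutting off the generating fields keeps them tangent to the surfaces.

(iii) Along a generic isotopy $g_t$, transversality of $g_tC$ and $C^*$ fails only at finitely many times, at each of which one pair of intersection points is born or dies. Between these times $[g_t]$ is constant. Across each of them, one of the two classes is obtained from the other by a finger move.

This is the standard description of a generic isotopy [FQ, Chapter 1]. To pass to double cosets, note that wherever the surfaces are transverse, the normal velocity of $g_tC$ is realized by a field tangent to $C^*$. On an interval without tangencies, say starting at $0$, its flow $a_t$ satisfies $a_tg_0C=g_tC$. Hence $g_0^{-1}a_t^{-1}g_t\in\mathcal B$. At a tangency, the same argument applies after factoring out the local finger move or its inverse.

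**Step 4: conclusion.** A *system* for $g$ is a product of finger moves for $g$ with disjoint boxes. Systems have uniformly bounded norm. Write $[g]\preceq[bg]$ when $b$ is a system for $g$. This does not depend on the representative $g$, since systems can be conjugated by $\mathcal A$.

Any two classes above $[g]$ have a common upper bound. Indeed, let $b,b'$ be systems for $g$. Make their arcs disjoint by general position, and then make their boxes disjoint by (i) and (ii). Then $[bb'g]$ lies above both $[bg]$ and $[b'g]$.

The relation is also transitive. Let $b$ be a system for $g$, and $b'$ a system for $bg$. Since $1+2<4$, we can make the arcs of $b'$ miss the Whitney discs of $b$. By (i) and (ii), we can then make the boxes of $b'$ miss these discs. The inverse of the second isotopy in (ii) now moves the boxes of $b'$ off the boxes of $b$. After these changes, $b'b$ is a system for $g$.

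Let $f\in G(X)$, perturbed so that $fC$ is transverse to $C^*$. By (iii), $[\mathrm{id}]$ and $[f]$ are joined by a finite chain in which consecutive classes are comparable. By induction along the chain, the two properties just proved give them a common upper bound. So $b'f\in\mathcal Ab\mathcal B$ for some systems $b,b'$, and the norm of $f$ is bounded independently of $f$. ∎

## 5. Fragmentation with respect to a fixed cover

The following proposition contains Theorem D(2).

**Proposition 9.** Let $n\ge3$. Let $X$ be $S^n$, a closed $n$-manifold with finite $\pi_1$ and $n\ge4$, or the shell $\{2<|x|<4\}\subset\mathbb R^n$. Let $\mathcal U=\{U_1,\dots,U_q\}$ be an open cover of $\overline X$; for the shell, these are open subsets of $\mathbb R^n$. Then the word length $\nu$ with respect to $\bigcup_jG(U_j)$ is bounded on $G(X)$.

*Proof.* We first show that there is $k$ such that every arc in $X$ is carried into some $U_j$ by a map $g$ with $\nu(g)\le k$.

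*Spheres and shells.* Let $V_\pm$ be open caps slightly larger than the northern and southern hemispheres. For the shell, multiply them by the interval $(2,4)$. Each $\overline{V_\pm}$ is carried into a member of $\mathcal U$ by a fixed map, which has finite length by (K2). So $\nu$ is bounded on $G(V_+)$. Given an arc, an element of $G(V_+)$ moves it off the north pole, or north ray, by general position, and then along meridians into $V_-$. This proves the claim in these cases.

*Closed manifolds with $n\ge4$.* Choose smooth $\chi_j:X\to[0,1]$ supported in $U_j$ such that the sets $\{\chi_j=1\}$ cover $X$. Choose $\eta$ so that $2\eta$ is below the injectivity radius and the $2\eta$-neighbourhood of $\operatorname{supp}\chi_j$ lies in $U_j$.

Let $\gamma$ be an arc and $\beta$ a smooth path at uniform distance less than $2\eta$ from it. Move $\gamma(t)$ towards $\beta(t)$ along the short geodesic, by the fraction $\chi_j(\beta(t))$. The moving part stays in $U_j$. Since $n\ge4$, an arbitrarily small perturbation makes this homotopy an isotopy of arcs, which extends to an ambient isotopy supported in $U_j$.

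Doing this for $j=1,\dots,q$ brings $\gamma$ as close to $\beta$ as we like, at cost at most $q$. Following the paths of Lemma 1, with $y_0\in U_1$, proves the claim.

Now let $s$ be a nontrivial slide and $h:\mathbb R^n\to X$ any embedding. Apply Lemma 4 to the cover $\{h^{-1}(U_j)\}$, and let $s'$ be one of the resulting slides. The set $h(F\times J)$ lies in an arc, so some $g$ with $\nu(g)\le k$ carries a neighbourhood of it into some $U_j$.

For small $W$, the map $g\circ hSh^{-1}$ therefore carries $h(N)$ into $U_j$. It has length at most $k+q$, and it conjugates $hs'h^{-1}$ into $G(U_j)$. Hence $\nu(hsh^{-1})$ is bounded independently of $h$.

The group $G(X)$ is bounded, by (K3) or Theorem D(3). The proposition follows from (∗). ∎

## 6. The upper bounds for optimal transport

**Proposition 10.** Let $n\ge3$ and let $B\subset\mathbb R^n$ be an open round ball. Every $f\in G(B)$ is a product of $O(1)$ Brenier diffeomorphisms with compact support in $B$.

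*Proof.* *Extension.* Suppose $u$ is smooth and $D^2u>0$ on $\bar B(0,2R)$. Then $\nabla u$ agrees on $B(0,R)$ with a compactly supported Brenier diffeomorphism. To construct it, take a cutoff $\chi$ equal to $1$ on $B(0,2R)$ and supported in $B(0,3R)$, and use $\nabla(\chi u+\theta(|x|))$. Here $\theta'=0$ on $[0,R]$, $\theta''>0$ on $(R,\infty)$, both $\theta''$ and $\theta'/r$ are large on $[2R,3R]$, and $\theta'(r)=r$ for large $r$.

*Approximation.* An elementary map has the form $e(x,t)=(x,\partial_tv(x,t))$ with $\partial_t^2v>0$. Put $u_\lambda=\frac\lambda2|x|^2+v$. On any given compact set, $D^2u_\lambda>0$ for large $\lambda$, and
$$\operatorname{diag}(\lambda^{-1}I,1)\circ\nabla u_\lambda=(x+\lambda^{-1}\nabla_xv,\ \partial_tv)\longrightarrow e\quad\text{in }C^\infty .$$
This is the anisotropic limit relating Brenier and Knothe maps in [CGS]. By Theorem D(1) and the extension step, every $h\in G(\mathbb R^n)$ is, on any closed ball, a $C^\infty$-limit of products $g$ of $O(1)$ compactly supported Brenier diffeomorphisms.

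*Exactness on a compact set $K$.* Cut off $h^{-1}g-\mathrm{id}$ outside a fixed large ball around $K$. This gives diffeomorphisms $e\to\mathrm{id}$, supported inside a fixed cube, with $h=ge^{-1}$ near $K$. Regard $e^{-1}$ as a diffeomorphism of a fixed flat torus and apply (K1).

An optimal diffeomorphism of the torus lifts to $x+\nabla\phi$. Minimality gives $I+D^2\phi\ge0$, and this matrix is invertible, so the lift is Brenier. Near $K$, the product of the lifts equals $e^{-1}$ up to a translation, which we absorb into the last factor. By the extension step, $h$ agrees near $K$ with a product of $O(1)$ compactly supported Brenier diffeomorphisms.

*Exactness everywhere.* Fix a compactly supported Brenier diffeomorphism $s\neq\mathrm{id}$. By (∗), $f$ is a product of $O(1)$ conjugates $hs^{\pm1}h^{-1}$. Each depends only on $h$ near $\operatorname{supp}s$, so the previous step factors $f$ exactly.

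Finally, conjugate by a small homothety so that all factors are supported in $B$. As in Lemma 2(d), this conjugation of $f$ is undone by a radial map supported in $B$, at the cost of two more factors. ∎

**Proof of Theorem A(1).** We begin with the standard decomposition into shells. Join the identity to $f$ by a smooth isotopy $f_t$ of $\mathbb R^n$. Such an isotopy is obtained from $(f(tx)-f(0))/t$ and the connectedness of the orientation-preserving affine group.

The map $(t,x)\mapsto f_t(x)$ is proper. So there are concentric spheres $\Sigma_j$, with radii tending to infinity, whose tracks lie in disjoint concentric open shells $A_j$. Cut off the generating field to obtain an isotopy $g_t$, compactly supported in each $A_j$ and equal to the identity elsewhere, that agrees with $f_t$ near every $\Sigma_j$. Then $g_t^{-1}f_t$ is the identity near every $\Sigma_j$.

Thus $f$ is a product of one element of $G(B)$, for a ball $B$, and two maps of the form $\prod_jg_j$. Here $g_j\in G(A_j')$, and the $A'_j$ form a locally finite sequence of concentric shells with disjoint closures. Proposition 10 handles the element of $G(B)$.

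For $\prod g_j$, conjugate by one radial map so that $A'_j=8^j\{2<|x|<4\}$. Fix a finite cover of $\{2\le|x|\le4\}$ by round balls inside $\{1<|x|<8\}$. By Propositions 9 and 10 and scaling, each $g_j$ is a product of the same number $O(1)$ of Brenier diffeomorphisms supported in $8^j\{1<|x|<8\}$.

These larger shells are disjoint and locally finite, so we can multiply the factorizations layer by layer. Each layer is a diffeomorphism of $\mathbb R^n$ with symmetric positive definite Jacobian. ∎

**Proposition 11.** Let $M$ be closed, $n\ge3$, and let $U=B(p,r_0)$, with $2r_0$ below the injectivity radius. Every $f\in G(U)$ is a product of $O(1)$ optimal diffeomorphisms.

*Proof.* Use normal coordinates at $p$.

First, a radial map $T$ supported in $B(p,2r_0)$ is optimal. If $\psi$ is its profile, put $\phi=\phi_0(d(p,\cdot))$ with $\phi_0'(r)=\psi(r)-r$. The function $r\mapsto\phi_0(r)+\frac12(r-r')^2$ is minimized where $\psi(r)=r'$. Also $d(x,y)\ge|d(p,x)-d(p,y)|$, with equality for $y=Tx$. So $x$ minimizes $\phi+\frac12d(\cdot,Tx)^2$. For $0<\delta<1$, let $R_\delta$ be such a map equal to $x\mapsto\delta x$ on $U$.

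Next let $b=\mathrm{id}+\nabla\phi$ be a Euclidean Brenier diffeomorphism with $\phi\in C_c^\infty(U)$. Put $\phi_\delta(x)=\delta^2\phi(x/\delta)$, and let $T_\delta=\exp(\nabla\phi_\delta)$, using the metric $g$ of $M$. The rescaled metrics converge smoothly to the Euclidean metric. Hence
$$R_\delta^{-1}T_\delta R_\delta\to b\quad\text{in }C^\infty(M).$$
For small $\delta$, it follows that $T_\delta$ is a diffeomorphism. Likewise $\operatorname{Hess}\phi_\delta+g\ge cg$, with $c>0$ independent of $\delta$.

We check that $T_\delta$ is optimal. Put $y=T_\delta x$ and $\Phi=\phi_\delta+\frac12d(\cdot,y)^2$. Since $|\phi_\delta|$ is of order $\delta^2$ and $|\nabla\phi_\delta|$ of order $\delta$, the point $x$ and all minimizers of $\Phi$ lie in a convex ball $B(y,C\delta)$. On this ball $\operatorname{Hess}\Phi\ge(c-C'\delta^2)g>0$. As $x$ is a critical point of $\Phi$, it is the minimizer.

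Now write $f=b_1\cdots b_k$ by Proposition 10. Then $R_\delta^{-1}T_{1,\delta}\cdots T_{k,\delta}R_\delta\to f$ in $C^\infty$. For small $\delta$, (K1) removes the error with $r(n)$ more factors. ∎

**Proof of Theorem B(1).** For $n\ge3$, apply Proposition 9 to a cover by small geodesic balls, and then Proposition 11.

On the circle, an orientation-preserving diffeomorphism is a rotation composed with a diffeomorphism $x+\phi'(x)$, where $\phi$ is periodic. The latter is optimal because $\frac12x^2+\phi$ is convex. For a fixed large $m$, every rotation is the $m$-th power of a rotation in the neighbourhood given by (K1). ∎

## 7. The lower bounds

**At least $n$ factors are needed.** We count jets, in the manner of Hilbert's argument on superpositions. Fix a point $p$. The $r$-jet at $p$ of a composition of $k$ maps $\exp(\nabla\phi_i)$ is a smooth function of the $(r+1)$-jets of the $\phi_i$ at the successive images of $p$. These data form a manifold of dimension $k\binom{n+r+1}{n}$.

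The $r$-jets at $p$ of diffeomorphisms isotopic to the identity contain an open subset of a manifold of dimension $n\binom{n+r}{n}$. If $k<n$, this dimension is the larger one for large $r$. By Sard's theorem, some jet is missed. This proves Theorem A(2) and the inequality $w(M)\ge n$.

**The plane.** If $b$ is a Brenier diffeomorphism of $\mathbb C$, then $(b(z)-b(z'))/(z-z')$ has positive real part. So if $f$ is a product of $k$ of them, the function $(f(z)-f(0))/z$ has a continuous argument on $\mathbb C\setminus\{0\}$ bounded in absolute value by $k\pi/2$. For $f(z)=e^{i|z|^2}z$, every continuous argument is unbounded. This proves Theorem A(3).

For Theorem B(2), put $D=\operatorname{diam}M$. We use two standard facts about an optimal diffeomorphism $T=\exp(\nabla\phi)$ [V, Chapters 7–10]. The curves $t\mapsto T_t(x)=\exp_x(t\nabla\phi)$ are minimizing geodesics, so they have speed at most $D$. Distinct curves do not collide for $0\le t\le1$, so the $T_t$ are homeomorphisms.

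**Infinite fundamental group, $n\ge2$.** We use displacement in the universal cover, as in [MR]. Fix $p\ne q$, with lifts $\tilde p,\tilde q$. Given $\alpha\in\pi_1(M,p)$, push $p$ around $\alpha$ by an isotopy fixing $q$. The end map $f$ has a lift that fixes $\tilde q$ and sends $\tilde p$ to $\alpha\tilde p$.

If $f$ is a product of $k$ optimal diffeomorphisms, it also has a lift moving every point by at most $kD$. Any two lifts differ by an isometry, so
$$d(\alpha\tilde p,\tilde q)\le d(\tilde p,\tilde q)+2kD .$$
The left side is unbounded in $\alpha$. Hence $w(M)=\infty$.

**The sphere and the projective plane, with any metric.** Identify the universal cover smoothly with $\mathbb C\cup\{\infty\}$. Consider the cross-ratio
$$\kappa=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}.$$
We claim that if four points move for unit time along geodesics of speed at most $D$, without colliding, then the net change of $\arg\kappa$ is at most a constant $C=C(M)$.

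Fix five disjoint closed discs, and divide time into intervals of a fixed small length $\tau$. At the start of each interval, one disc contains none of the four points. Use a fixed Möbius coordinate with its pole at the centre of that disc. During the interval, positions and velocities stay uniformly bounded in this coordinate.

The geodesic equation is then uniformly Lipschitz, so each difference $\zeta=z_i-z_j$ satisfies $|\zeta''|\le C_0(|\zeta|+|\zeta'|)$. Measure time from the start of the interval and put $m=|\zeta(0)|+|\zeta'(0)|$. For $\tau$ small in terms of $C_0$, Gronwall's inequality gives
$$|\zeta(t)-\zeta(0)|+|\zeta'(t)-\zeta'(0)|<m/2 .$$
If $|\zeta(0)|\ge m/2$, then $\zeta$ stays in a half-plane bounded by a line through $0$. Otherwise $\langle\zeta,\zeta'(0)\rangle$ is strictly increasing, so $\zeta$ meets the line $\zeta'(0)^\perp$ at most once. In both cases $\arg\zeta$ changes by at most $2\pi$. The claim follows.

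Now take an isotopy supported in a small disc of $M$ that rotates an inner disc through $N$ full turns, and let $f$ be its end map. In a lift of the inner disc, take $z_3$ at the centre and $z_1$ elsewhere. Take $z_2,z_4$ outside all lifts of the small disc. Along the lifted isotopy, $\kappa$ winds $\pm N$ times.

A factorization of $f$ into $k$ optimal diffeomorphisms gives a second path of homeomorphisms from the identity to $f$, along whose lift $\arg\kappa$ changes by at most $kC$. The two lifted paths have the same endpoint, since the nontrivial deck transformation, if there is one, reverses orientation.

Along a loop of homeomorphisms, the winding number of $\kappa$ is constant on the connected space of quadruples of distinct points. It changes sign when $z_1$ and $z_2$ are exchanged, so it is zero. Hence $2\pi N\le kC$, and $w(M)=\infty$. This completes the proof of Theorem B. ∎

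## 8. Proof of Corollary C

The reduction to a factorization follows the approach of [AG3]. Put $\tau=T/N(n)$. By pole placement, a preliminary linear feedback gives $A$ distinct eigenvalues in $\frac{2\pi i}\tau\mathbb Z$, so that $e^{\tau A}=I$.

Choose a nonzero smooth $\omega\ge0$ supported in $(0,\tau)$, and put
$$W_t=\int_0^t\omega(s)\,e^{-sA}BB^{\top}e^{-sA^{\top}}ds .$$
By controllability, each $W_t$ is either zero or positive definite. Change coordinates linearly so that $W_\tau=I$. In these coordinates, factor the given diffeomorphism by Theorem A. The uniform bound is needed here, because the coordinates depend on $\tau$.

It remains to realize one factor $b=\nabla u$ in time $\tau$. The control $\omega(t)B^{\top}e^{-tA^{\top}}(b(y)-y)$ steers $y$ to $b(y)$ along
$$x_t(y)=e^{tA}\big((I-W_t)y+W_tb(y)\big).$$
Each $x_t$ is a diffeomorphism. This is clear when $W_t=0$. Otherwise $0<W_t\le I$, and $W_t^{-1}e^{-tA}x_t$ is the gradient of
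$$u(y)+\tfrac12\langle(W_t^{-1}-I)y,y\rangle .$$
This function has positive definite Hessian. It is superlinear because $u$ is convex with surjective gradient. So its gradient is a diffeomorphism of $\mathbb R^n$.

Substituting $y=x_t^{-1}(x)$ expresses the control as a smooth feedback. It vanishes near $t=0$ and $t=\tau$, so the $N(n)$ feedbacks concatenate smoothly. ∎
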